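\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\renewcommand{\phi}{\varphi}
\newcommand{\calO}{\mathcal O}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calX}{\mathcal X}
\newcommand{\frako}{\mathfrak o}
\newcommand{\frakp}{\mathfrak p}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Sq}{\mathrm{Sq}_{\mathrm{odd}}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\nr}{nr}

\newtheorem{lem}{Lemma}
\numberwithin{lem}{section}
\newtheorem{prop}[lem]{Proposition}
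\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[lem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Nonvanishing of quaternionic modular forms modulo primes]
{Nonvanishing of quaternionic modular forms and toric periods modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The values of a definite quaternionic modular form govern both the vanishing
of twisted central $L$-values and their divisibility by primes. We show that
every trivial weight eigenform on a maximal order of discriminant $N$, with
coefficients in any ring, is nonzero on $\gg N^{1-\epsilon}$ ideal classes.
The exponent is best possible. The reason is that any smaller set of ideal
classes expands losslessly under $T_p$ for almost all primes $p$ up to a small
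power of $N$. We give two applications in prime level. The theta series in
$O(N^\epsilon)$ columns of the Brandt matrix generate all weight $2$ modular
forms over $\Z[\frac12]$. Also, every newform has a nonvanishing class group
twist, with control at any given prime, for almost all inert imaginary
quadratic fields of discriminant beyond $N^{5/6+\epsilon}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Write $\Sq$ for the set of squarefree integers $N>1$ with an odd number of
prime factors. For $N\in\Sq$, let $\calO$ be a maximal order in the definite
quaternion algebra $B$ of discriminant $N$. Its right ideal classes form a set
$\Cl(\calO)$ of size $h=N^{1+o(1)}$. Functions on this set are quaternionic
modular forms of trivial weight, and the nonconstant complex eigenforms $\phi$
correspond to the newforms $f\in S_2(N)$.

Martin and Wiebe \cite{MW} asked how often an eigenform takes the value $0$.
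The question matters for $L$-functions. If $\phi(x)\ne0$, and the integers of an
imaginary quadratic field $K$ embed in the left order of $x$, then
$L(\frac12,\phi_K\otimes\chi)\ne0$ for some class group character $\chi$.
Martin and Wiebe conjectured that almost all eigenforms have no zeroes apart from
those forced by local signs. For an arbitrary eigenform, they noted that the sup
norm bound of \cite{BM} provides $N^{1/24-\epsilon}$ nonzero values. The later
bound of Khayutin, Nelson and Steiner \cite{KNS} raises this to
$N^{1/2-\epsilon}$.

In arithmetic applications one often needs to know that a value is nonzero
modulo a prime $\lambda$. This is the case in Vatsal's work on anticyclotomic
$L$-values \cite{Va}, and in the integral form of the basis problem. Sup norm
bounds give no information of this kind. Here we determine the correct exponent
for the number of nonzero values, for every eigenform and modulo every prime.

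We do not prove the conjecture of \cite{MW}, and our bound falls short of a
positive proportion by a factor $N^\epsilon$. On the other hand, it has no
exceptional eigenforms or primes, and both of our applications depend on this.

\subsection{Zeroes modulo primes}
Hecke operators act on functions from $\Cl(\calO)$ to any abelian group $A$. We
call a nonzero function $\phi:\Cl(\calO)\to A$ an \emph{eigenform} if, for each
$p\nmid N$, we have $T_p\phi=a_p\circ\phi$ for some endomorphism $a_p$ of $A$.
This covers eigenforms over any commutative ring.

\begin{thm}[see Theorem \ref{thm:support}]\label{thm:main}
For each $\epsilon>0$ there is a constant $c_\epsilon>0$ such that, for all
$N\in\Sq$ and all abelian groups $A$, every eigenform $\phi:\Cl(\calO)\to A$ is
nonzero on at least $c_\epsilon N^{1-\epsilon}$ ideal classes.
\end{thm}

Let $\lambda$ be a finite place of $\overline\Q\subset\C$. We say a complex
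eigenform is \emph{normalized at $\lambda$} if its values are algebraic and
$\min_x\ord_\lambda\phi(x)=0$. This can always be arranged by scaling. Reducing
modulo $\lambda$ gives the following.

\begin{cor}\label{cor:units}
If a complex eigenform is normalized at $\lambda$, then at least
$c_\epsilon N^{1-\epsilon}$ of its values are $\lambda$-adic units.
\end{cor}

Theorem \ref{thm:main} comes from a statement about arbitrary sets of ideal
classes. For $S\subset\Cl(\calO)$, let $\calN_p(S)$ be the set of $p$-neighbors
of $S$, i.e., the support of $T_p\one_S$. When $N$ is prime, $S$ is a set of
supersingular elliptic curves in characteristic $N$, and $\calN_p(S)$ consists of
the curves $p$-isogenous to one of them. Let $\mu$ be the natural probability
measure on $\Cl(\calO)$. Trivially $\mu(\calN_p(S))\le(p+1)\mu(S)$. One says that
$S$ expands \emph{losslessly} when this is nearly an equality.

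\begin{thm}\label{thm:lossless}
Fix $\eta,\theta\in(0,1)$, and let $N\in\Sq$ be large in terms of $\eta$ and
$\theta$. Let $S\subset\Cl(\calO)$ be any set with $\mu(S)\le N^{-\eta}$. Then
\[ \mu(\calN_p(S))\ge(1-\theta)(p+1)\mu(S) \]
for all primes $p\le N^\eta$ not dividing $N$, outside a set of primes satisfying
$\sum\frac{\log p}p\le\theta\log N$.
\end{thm}

For comparison, the sum of $\frac{\log p}p$ over all $p\le N^\eta$ is
$\eta\log N+O(1)$.

Once the expansion factor is above $\frac12(p+1)$, there are classes with
exactly one neighbor in $S$. If $S$ is the support of $\phi$, no cancellation can
occur in $T_p\phi$ at such a class, whatever the coefficients are. This use of
unique neighbors is standard in coding theory \cite{SS}. The difficulty is that
the Ramanujan bound yields only a factor of about $\frac12(p+1)$, by a theorem of
Kahale \cite{Ka}. Kamber and Kaufman \cite{KK} showed that this is sharp for
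certain quaternionic graphs over function fields. Their graphs, on $n$ vertices,
even carry an eigenfunction of a single Hecke operator with only $O(\sqrt n)$
nonzero values. Earlier nonlocalization theorems for graphs, such as \cite{BL},
assume there are few short cycles and give a small power of $n$.

We get past Kahale's bound by averaging over $p$. For a newform $g$, the
Ramanujan bound says $a_p(g)^2\le4p$, but the mean of $a_p(g)^2/p$ should be $1$.
We cannot prove this for every $g$ using only primes below $N^\eta$. However, a
log-free zero density estimate shows that it fails for only boundedly many $g$.
These few forms cannot be ignored on the grounds of their number, because
$\one_S$ might lie almost entirely in their span. The main observation is that
the sets $\calN_p(S)$ live on about $\log N$ different scales, and a single form
can correlate with them on only boundedly many of these.

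\subsection{Theta series}
Now let $N$ be prime. To each pair $x,y\in\Cl(\calO)$ is attached a quaternary
theta series $\theta_{x,y}\in M_2(N)$, whose coefficients are, up to a constant,
the $(x,y)$-entries of the Brandt matrices. Hecke expected that a single column
$\{\theta_{x,y}\}_y$ would be a basis of $M_2(N)$. This holds exactly when no
eigenform vanishes at $x$, and it fails for one of the columns when $N=37$.
Eichler proved that the $h$ columns together span $M_2(N)$ (see \cite{Gr}), and
Emerton \cite{Em} proved the same over $\Z$. We show that very few columns are
needed.

\begin{thm}\label{thm:theta}
For $N$ prime, there is a set $Y\subset\Cl(\calO)$ with
$|Y|\ll_\epsilon N^\epsilon$ such that every form in $M_2(N)$ with Fourier
coefficients in $\Z[\frac12]$ is a $\Z[\frac12]$-linear combination of the
$\theta_{x,y}$ with $x\in Y$ and $y\in\Cl(\calO)$.
\end{thm}

In particular, for each odd prime $\ell$, some column contains
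$\gg N^{1-\epsilon}$ theta series which are linearly independent modulo $\ell$.

\subsection{Nonvanishing of $L$-values}
Let $K=\Q(\sqrt{-D})$ have discriminant $-D$ and class number $h_K$, with $N$
inert in $K$. An embedding of $\frako_K$ in a maximal order of $B$ and a character
$\chi$ of $\Cl(K)$ determine a period $P_{K,\chi}(\phi)$. By \cite{Wa} and
\cite{Gr}, it is essentially the square root of the algebraic part of
$L(\frac12,\phi_K\otimes\chi)$.

For fixed $\phi$ and large $D$, some such period is nonzero by equidistribution
\cite{MV}. When $N$ varies, that approach requires $D$ to exceed a large power of
$N$. For instance, \cite{LMY} shows that CM points cover $\Cl(\calO)$ when
$D\gg N^{18+\epsilon}$. Martin and Wiebe \cite[Theorem 1.5]{MW} reach small $D$ by
assuming that $\phi$ has no zeroes. We obtain their conclusion for almost all $K$
with no assumption on $\phi$, in a range where $D$ may be smaller than $N$.

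\begin{thm}\label{thm:L}
Let $N$ be an odd prime, and $\phi$ a complex cuspidal eigenform normalized at
$\lambda$. Consider the fields $K$ with $D\le X$ in which $N$ is inert. For all but
\[ O_\epsilon\big((N^{5/6}+N^{1/4}X^{1/2})(NX)^\epsilon\big) \]
of them, there are an embedding and a character $\chi$ of $\Cl(K)$ such that
\[ \ord_\lambda P_{K,\chi}(\phi)\le\ord_\lambda h_K,\qquad
L(\tfrac12,\phi_K\otimes\chi)\ne0. \]
In particular, this holds for $100\%$ of these fields as $N\to\infty$ with
$X\ge N^{5/6+\epsilon}$, uniformly in $\phi$ and $\lambda$.
\end{thm}

Thus the period is a $\lambda$-adic unit whenever $\lambda\nmid h_K$. Note that
$\phi$ may have either root number.

\subsection*{Notation}
The letters $p,q$ denote primes, except that $q=e^{2\pi iz}$ in Fourier
expansions. We put $L=\log N$. Central points of $L$-functions are at
$s=\frac12$. Implied constants depend only on the indicated parameters and on
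$\epsilon$, whose value may change from line to line. The constant in Theorem
\ref{thm:L} is ineffective, as we use Siegel's bound for $h_K$.

\section{Quaternionic modular forms}

We collect the facts we need, referring to \cite[Section 2]{MW} and \cite{Gr} for
details. Identify $\Cl(\calO)$ with
$B^\times\backslash\hat B^\times/\hat\calO^\times$. For $x\in\hat B^\times$, let
$\calO_x=B\cap x\hat\calO x^{-1}$ be its left order, and put
$e_x=[\calO_x^\times:\Z^\times]$. Eichler's mass formula reads
\[ m:=\sum_{x\in\Cl(\calO)}\frac1{e_x}=\frac1{12}\prod_{p\mid N}(p-1). \]
Define $\mu(\{x\})=(me_x)^{-1}$. Then
\begin{equation}\label{eq:count}
|S|\ge m\mu(S)\gg N^{1-\epsilon}\mu(S)
\end{equation}
for any $S\subset\Cl(\calO)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$
for the inner product and norm on the real Hilbert space $L^2(\mu)$.

The Hecke operators are given by the Brandt matrices:
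\[ (T_n\phi)(x)=\sum_yB_n(x,y)\phi(y). \]
The entries $B_n(x,y)$ are nonnegative integers, so this makes sense for $\phi$
with values in any abelian group. The row sums of $B_n$ are at most
$\sum_{d\mid n}d$, and those of $B_p$ equal $p+1$ for $p\nmid N$. On $L^2(\mu)$,
the $T_n$ commute and are self-adjoint.

Choose an orthonormal basis $\{\one\}\cup\calB$ of eigenforms in $L^2(\mu)$. The
Jacquet--Langlands correspondence matches $\calB$ with the newforms in $S_2(N)$,
and we use it to attach $L$-functions to elements of $\calB$. For $g\in\calB$ and
$p\nmid N$, write $T_pg=\sqrt p\,\lambda_g(p)g$. The Ramanujan bound is
\begin{equation}\label{eq:ram}
|\lambda_g(p)|\le2.
\end{equation}

For $p\nmid N$, the function $T_p\one_S$ counts the $p$-neighbors of a class which
lie in $S$, with multiplicity. It takes nonnegative integer values and has mean
$(p+1)\mu(S)$. Let $U_p(S)\subset\calN_p(S)$ be the set where it equals $1$.
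Comparing means in $T_p\one_S\ge2\cdot\one_{\calN_p(S)}-\one_{U_p(S)}\ge\one_{\calN_p(S)}$
gives
\begin{equation}\label{eq:unique}
\mu(\calN_p(S))\le(p+1)\mu(S),\qquad
\mu(U_p(S))\ge2\mu(\calN_p(S))-(p+1)\mu(S).
\end{equation}

\begin{example}\label{ex:37}
For $N=37$ there are three classes $x_1,x_2,x_3$, and the cuspidal eigenforms have
values $\phi_1=(2,-1,-1)$ and $\phi_2=(0,1,-1)$ \cite[Example 2.1]{MW}. Both are
normalized at every $\lambda$. The zero of $\phi_2$ is forced by its sign. The
form $\phi_1$ has no zeroes over $\C$, but it acquires one modulo $2$.
\end{example}

\section{Expansion under Hecke operators}

In this section we prove Theorem \ref{thm:lossless}. Fix $\eta\in(0,1)$, and a
smooth function $W\ge0$ which is compactly supported in $(0,\eta)$ and has integral
$1$. Put
\[ w(p)=\frac{\log p}{pL}\,W\Big(\frac{\log p}L\Big)\quad(p\nmid N). \]
All sums weighted by $w$ are over primes not dividing $N$. Only $O_W(1)$ prime
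factors of $N$ lie in the range allowed by $W$, so Mertens' estimate gives
\begin{equation}\label{eq:w}
\sum_pw(p)=1+O_W(L^{-1}),\qquad \sum_{P<p\le2P}w(p)\ll_WL^{-1}\quad(P>0).
\end{equation}

\subsection{Exceptional eigenforms}
We use the following log-free zero density estimate. The first estimates of this
kind for families of automorphic forms are due to Kowalski and Michel \cite{KM}.

\begin{thm}[{Thorner--Zaman \cite[Theorem 1.2]{TZ}}]\label{thm:TZ}
Let $\pi$ run over the unitary cuspidal automorphic representations of $\GL_n$
over $\Q$ with analytic conductor at most $Q$ and central character trivial on
$\R_{>0}$. Let $N_\pi(\sigma,T)$ count the zeroes $\beta+i\gamma$ of $L(s,\pi)$
with $\beta>\sigma$ and $|\gamma|\le T$. For $Q,T\ge1$ and $0\le\sigma\le1$,
\[ \sum_\pi N_\pi(\sigma,T)\ll_n(QT)^{10^7n^4(1-\sigma)}. \]
\end{thm}

\begin{prop}\label{prop:exc}
Let $\kappa>0$. For $N$ large in terms of $W$ and $\kappa$, there is a set
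$\calE\subset\calB$ with $|\calE|\ll_{W,\kappa}1$ such that
\[ \sum_pw(p)\lambda_g(p)^2\le1+\kappa\qquad(g\in\calB\smallsetminus\calE). \]
\end{prop}

\begin{proof}
Newforms of squarefree level and trivial character do not have complex
multiplication. Hence $\Sym^2g$ is a cuspidal representation of $\GL_3$ \cite{GJ}.
It has conductor $N^2$ and gamma factor $\Gamma_\R(s+1)\Gamma_\C(s+1)$. It
determines $g$ up to a quadratic twist \cite[Theorem 4.1.2]{Ra}, and a nontrivial
quadratic twist of $g$ does not have squarefree level. So $g\mapsto\Sym^2g$ is
injective on $\calB$.

Let $R\ge1$ be a constant to be chosen, and assume $L\ge2R$. Let $\calE$ consist of
those $g$ for which $L(s,\Sym^2g)$ has a zero $\rho$ with $|\rho-1|\le R/L$. Theorem
\ref{thm:TZ}, with $Q\ll N^2$, $T=1$ and $\sigma=1-2R/L$, shows $|\calE|\ll_R1$.

Now take $g\notin\calE$, and write
$-\frac{L'}L(s,\Sym^2g)=\sum\Lambda_g(n)n^{-s}$. Then
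$|\Lambda_g(n)|\le3\Lambda(n)$, and $\Lambda_g(p)=(\lambda_g(p)^2-1)\log p$ for
$p\nmid N$. Let $\rho$ run over the nontrivial zeroes, and put $s_0=1+1/L$. The
Hadamard factorization \cite[Theorem 5.6]{IK} gives
\[ \sum_\rho\mathrm{Re}\,\frac1{s_0-\rho}
=\log N-\sum_n\frac{\Lambda_g(n)}{n^{s_0}}+O(1)\ll L. \]
Since $\mathrm{Re}(s_0-\rho)\ge1/L$, each term on the left is at least
$L(1+L|\rho-1|)^{-2}$. Therefore
\begin{equation}\label{eq:zeros}
\sum_\rho(1+L|\rho-1|)^{-2}\ll1.
\end{equation}

Put $\widetilde W(z)=\int W(u)e^{zu}\,du$. Integration by parts gives
$\widetilde W(z)\ll_W(1+|z|)^{-3}$ for $\mathrm{Re}\,z\le0$. By Mellin inversion
and a contour shift, we have the explicit formula
\[ \frac1L\sum_n\frac{\Lambda_g(n)}n\,W\Big(\frac{\log n}L\Big)
=-\sum_\rho\widetilde W\big((\rho-1)L\big)+O_W(L^{-1}). \]
The error term accounts for the trivial zeroes, which are at negative integers and
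have multiplicity at most $2$. As $L|\rho-1|>R$ for all $\rho$, the sum over zeroes
is $O_W(R^{-1})$ by \eqref{eq:zeros}. Higher prime powers and the primes dividing
$N$ contribute $O_W(L^{-1})$ to the left side. With \eqref{eq:w}, this yields
\[ \sum_pw(p)\lambda_g(p)^2=1+O_W(R^{-1}+L^{-1}). \]
It remains to take $R$ large in terms of $W$ and $\kappa$.
\end{proof}

\subsection{Neighbors at different scales}
Let $S\subset\Cl(\calO)$ be nonempty, and set $\delta=\mu(S)$. For $p\nmid N$, put
\[ \xi_p=\frac{\one_{\calN_p(S)}}{\sqrt{(p+1)\delta}},\qquad
b_p=\|\xi_p\|^2=\frac{\mu(\calN_p(S))}{(p+1)\delta}. \]
By \eqref{eq:unique} we have $b_p\le1$, and we want to show that $b_p$ is usually
close to $1$. The next lemma will dispose of the exceptional eigenforms. It holds
for any function, so it requires no knowledge of their $L$-functions.

\begin{lem}\label{lem:scales}
For any $g\in L^2(\mu)$ with $\|g\|=1$, we have
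$\sum_pw(p)\langle g,\xi_p\rangle^2\ll_WL^{-1}$.
\end{lem}

\begin{proof}
For $p\le q$, the intersection of $\calN_p(S)$ and $\calN_q(S)$ has measure at most
$(p+1)\delta$. Hence
\[ 0\le\langle\xi_p,\xi_q\rangle\le\sqrt{\frac{p+1}{q+1}}\le2\sqrt{p/q}. \]
Splitting $q/p$ into dyadic ranges and using \eqref{eq:w}, we get
\[ \Delta:=\max_p\sum_qw(q)\langle\xi_p,\xi_q\rangle
\ll_WL^{-1}\sum_{j\in\Z}2^{-|j|/2}\ll_WL^{-1}. \]
Let $c_p=\langle g,\xi_p\rangle$ and $\Sigma=\sum w(p)c_p^2$. Then
$\Sigma=\langle g,\sum w(p)c_p\xi_p\rangle$. By Cauchy--Schwarz and the inequality
$|c_pc_q|\le\frac12(c_p^2+c_q^2)$,
\[ \Sigma^2\le\sum_{p,q}w(p)w(q)|c_pc_q|\langle\xi_p,\xi_q\rangle\le\Delta\Sigma. \]
Thus $\Sigma\le\Delta$.
\end{proof}

\subsection{Counting neighbors}

\begin{prop}\label{prop:avg}
As $N\to\infty$ along $\Sq$, we have $\sum_pw(p)(1-b_p)\to0$, uniformly over all
nonempty $S$ with $\mu(S)\le N^{-\eta}$.
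\end{prop}

\begin{proof}
Fix $\kappa>0$, take $\calE$ as in Proposition \ref{prop:exc}, and let $\Pi$ be the
orthogonal projection onto its span. Decompose
\[ \one_S=\delta\one+u+v, \]
where $u=\Pi\one_S$ and $v$ lies in the span of $\calB\smallsetminus\calE$. Both
$\|u\|^2$ and $\|v\|^2$ are at most $\delta$.

Because $T_p\one_S$ is supported on $\calN_p(S)$, we have
$\langle T_p\one_S,\xi_p\rangle=\sqrt{(p+1)\delta}$. We bound the three parts of
this inner product. The constant part is $\sqrt{(p+1)\delta}\,\mu(\calN_p(S))$.
Since $T_pu$ is in the span of $\calE$, \eqref{eq:ram} gives
\[ |\langle T_pu,\xi_p\rangle|=|\langle T_pu,\Pi\xi_p\rangle|
\le2\sqrt{p\delta}\,\|\Pi\xi_p\|. \]
Lastly, $|\langle T_pv,\xi_p\rangle|\le\|T_pv\|\sqrt{b_p}$. Dividing by
$\sqrt{(p+1)\delta}$, we arrive at
\begin{equation}\label{eq:key}
1\le(p+1)\delta+2\|\Pi\xi_p\|+\frac{\|T_pv\|}{\sqrt{(p+1)\delta}}\,\sqrt{b_p}.
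\end{equation}

Now multiply by $w(p)$ and sum. The left side becomes $1+o(1)$. The first term on
the right contributes $o(1)$, as $W$ is compactly supported in $(0,\eta)$ and
$\delta\le N^{-\eta}$. So does the second, by Cauchy--Schwarz, since Lemma
\ref{lem:scales} gives
\[ \sum_pw(p)\|\Pi\xi_p\|^2=\sum_{g\in\calE}\sum_pw(p)\langle g,\xi_p\rangle^2
\ll_{W,\kappa}L^{-1}. \]
For the third, Proposition \ref{prop:exc} gives
\[ \sum_pw(p)\frac{\|T_pv\|^2}{(p+1)\delta}
\le\frac1\delta\sum_{g\in\calB\smallsetminus\calE}\langle v,g\rangle^2
\sum_pw(p)\lambda_g(p)^2\le1+\kappa. \]
One more application of Cauchy--Schwarz shows that
\[ 1-o(1)\le(1+\kappa)\sum_pw(p)b_p, \]
uniformly in $S$. Since $\kappa$ is arbitrary and $b_p\le1$, the claim follows from
\eqref{eq:w}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lossless}]
We may assume that $S$ is nonempty and $\theta<\eta$. Choose $W$ to be strictly
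positive on $I=[\theta/4,\eta-\theta/4]$. By Proposition \ref{prop:avg}, the primes
with $b_p<1-\theta$ and $(\log p)/L\in I$ have $\sum\frac{\log p}p=o(L)$. The primes
$p\le N^\eta$ with $(\log p)/L\notin I$ have
$\sum\frac{\log p}p\le\frac\theta2L+O(1)$.
\end{proof}

\section{Bounds on zeroes}

\subsection{Unique neighbors}
Our argument bounds how often an eigenform takes any given value, so we state it in
that generality. Let $\phi:\Cl(\calO)\to A$ be an eigenform, let $a\in A$, and put
\[ S=\{x\in\Cl(\calO):\phi(x)\ne a\}. \]
We assume that $S$ is nonempty, which is automatic if $a=0$. As before,
$\delta=\mu(S)$.

\begin{lem}\label{lem:stop}
If $p\nmid N$ and $(p+2)\delta<1$, then $\mu(\calN_p(S))\le\frac12(p+2)\delta$. In
particular, $b_p\le\frac23$.
\end{lem}

\begin{proof}
The function $\psi=\phi-a$ has support $S$. It satisfies
$T_p\psi=a_p\circ\psi+c$, where $c=a_p(a)-(p+1)a$ is a constant. By
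\eqref{eq:unique} and the hypothesis, some class lies outside $S\cup\calN_p(S)$.
Evaluating there shows $c=0$. Hence $T_p\psi$ vanishes outside $S$.

If $x\in U_p(S)$, then $(T_p\psi)(x)=\psi(y)$ for a single $y\in S$, and this is
nonzero. Thus $U_p(S)\subset S$. Now \eqref{eq:unique} gives
$2\mu(\calN_p(S))\le(p+1)\delta+\delta$.
\end{proof}

\begin{thm}\label{thm:support}
We have $\mu(S)\gg_\epsilon N^{-\epsilon}$, where the implied constant depends only
on $\epsilon$.
\end{thm}

Taking $a=0$ and using \eqref{eq:count}, we obtain Theorem \ref{thm:main}.

\begin{proof}
Suppose $\mu(S)\le N^{-\epsilon}$, where $0<\epsilon<1$. Take $\eta=\epsilon$ in the
previous section. For large $N$, Lemma \ref{lem:stop} applies to every prime with
$w(p)\ne0$, so $\sum w(p)(1-b_p)\ge\frac13+o(1)$. By Proposition \ref{prop:avg}, $N$
is then bounded in terms of $\epsilon$. These finitely many $N$ are absorbed in the
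constant.
\end{proof}

\subsection{A conditional result}
Under the Riemann hypothesis there are no exceptional eigenforms, and much smaller
primes can be used.

\begin{prop}\label{prop:grh}
Assume the Riemann hypothesis for $L(s,\Sym^2g)$ for all $g\in\calB$. Then
$\mu(S)\gg(\log N)^{-2}$.
\end{prop}

\begin{proof}
Let $P=CL^2$ for a large absolute constant $C$. Fix a smooth $V\ge0$, supported in
$[1,2]$ and of integral $1$, and replace the weights above by
$w(p)=P^{-1}V(p/P)\log p$. Under our assumption, the explicit formula gives
$\sum\Lambda_g(n)V(n/P)\ll\sqrt P\,L$. Higher prime powers and the primes dividing
$N$ contribute $O(\sqrt P+L)$ to this sum. By the prime number theorem, both
$\sum w(p)$ and $\sum w(p)\lambda_g(p)^2$ then lie in $[0.99,1.01]$ for all
$g\in\calB$, once $C$ is large enough.

Suppose $\delta\le(300P)^{-1}$. Summing \eqref{eq:key} with $\calE$ empty gives
$0.97\le(1.01\sum w(p)b_p)^{1/2}$. Hence $b_p>\frac23$ for some $p\le2P$ with
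$p\nmid N$, contrary to Lemma \ref{lem:stop}.
\end{proof}

\section{Theta series}

In this section $N$ is prime. Let $\calX$ be the free abelian group on the symbols
$[x]$, $x\in\Cl(\calO)$. It is a module over the Hecke algebra $\T=\Z[T_n:n\ge1]$
via $T_n[x]=\sum_yB_n(x,y)[y]$. The theta series are
\[ \theta_{x,y}=\frac12+\sum_{n\ge1}e_yB_n(x,y)q^n. \]
They lie in the lattice $\calM\subset M_2(N)$ of forms with constant term in
$\frac12\Z$ and all other coefficients in $\Z$. They extend to a $\T$-bilinear map
$\theta:\calX\times\calX\to\calM$. We need two known facts.

\begin{enumerate}
\item[(a)] The $\theta_{x,y}$ span $\calM$ over $\Z$. This is the main theorem of
Emerton \cite{Em}.
\item[(b)] The module $\calX$ is locally free of rank $1$ at each maximal ideal of
$\T$ of odd residue characteristic. Emerton \cite{Em} shows that local freeness is
equivalent to the Gorenstein property, which Mazur \cite[II.14--16]{Ma} proved at
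these ideals.
\end{enumerate}

\begin{prop}\label{prop:gen}
There is a set $Y\subset\Cl(\calO)$ with $|Y|\ll_\epsilon N^\epsilon$ which generates
$\calX[\frac12]$ as a module over $\T[\frac12]$.
\end{prop}

\begin{proof}
We may assume $N$ is odd. For a prime ideal $\frakp$ of $\T[\frac12]$ with residue
field $k(\frakp)$, let $\phi_\frakp(x)$ be the image of $[x]$ in
$\calX\otimes_\T k(\frakp)$. This space is a line by (b), and $\phi_\frakp$ is an
eigenform. By Theorem \ref{thm:support}, its support has measure at least
$\delta_0\gg N^{-\epsilon}$, with $\delta_0$ independent of $\frakp$.

Suppose we are given $r\ge1$ such prime ideals. Choose
$k=\lceil\delta_0^{-1}\log2r\rceil$ classes independently according to $\mu$. The
probability that one of the $\phi_\frakp$ vanishes at all of them is at most
$re^{-k\delta_0}\le\frac12$. So some set of at most $k$ classes meets the support of
each of these $\phi_\frakp$.

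We first apply this to the minimal primes, of which there are at most $h$. This gives
a set $Y_1$ of size $O(N^\epsilon)$. Since $\T\otimes\Q$ is a product of fields,
$Y_1$ generates $\calX\otimes\Q$. Thus it generates a submodule $\calX_1$ of finite
index in $\calX[\frac12]$.

Next we bound this index. The $T_n$ with $n\le N$ distinguish the complex eigenforms:
$T_2$ separates $\one$ from the cusp forms by \eqref{eq:ram}, and the Sturm bound
separates the cusp forms from each other. So these $T_n$ generate the
$h$-dimensional algebra $\T\otimes\Q$, which is therefore spanned by monomials in them
of degree less than $h$. Such a monomial sends $[x]$ to an integer vector of
$\ell^1$-norm at most $N^{2h}$. Hence $\calX_1$ contains $h$ linearly independent
integer vectors of this size, and its index is at most $N^{2h^2}$.

It follows that $\calX[\frac12]/\calX_1$ is supported on at most $2h^2\log_2N$ maximal
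ideals. If there are any, we apply the random choice to them to get a second set
$Y_2$ of size $O(N^\epsilon)$. By Nakayama's lemma, $Y_2$ generates $\calX[\frac12]$
locally at each of these ideals. At all other maximal ideals $Y_1$ already does. So
we may take $Y=Y_1\cup Y_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
Take $Y$ as in Proposition \ref{prop:gen}. Any class can be written as
$[x']=\sum_{x\in Y}t_x[x]$ with $t_x\in\T[\frac12]$. Then
$\theta_{x',y}=\sum_{x\in Y}\theta([x],t_x[y])$, which is a $\Z[\frac12]$-linear
combination of theta series in the columns indexed by $Y$. Now apply (a).
\end{proof}

\begin{rem}
We inverted $2$ only because (b) can fail at maximal ideals above $2$. For those $N$
where it does not, the same proof works over $\Z$. Under the hypothesis of Proposition
\ref{prop:grh}, it gives $|Y|\ll(\log N)^3$.
\end{rem}

\begin{example}
We return to Example \ref{ex:37}. Here $T_2[x_2]=[x_1]+2[x_3]$ and
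$T_{37}[x_2]=[x_3]$. So $[x_2]$ generates $\calX$, and its column is a $\Z$-basis of
$\calM$. The column of $x_1$ does not even span over $\C$, because $\phi_2(x_1)=0$.
\end{example}

\section{Periods and $L$-values}

Let $N$ be an odd prime. Throughout this section, $K=\Q(\sqrt{-D})$ is an imaginary
quadratic field of discriminant $-D$ in which $N$ is inert.

\subsection{Fields which avoid a set of classes}
We say that $K$ \emph{avoids} $S\subset\Cl(\calO)$ if $\frako_K$ embeds in no
$\calO_x$ with $x\in S$. We will bound the number of such fields using Gross's theta
series of weight $\frac32$ \cite[Sections 12--13]{Gr}.

Let $R_x(n)$ be the number of elements of $\Z+2\calO_x$ with trace $0$ and reduced norm
$n$. For $F\in L^2(\mu)$, put
\[ \Theta_F=\sum_{n\ge0}c_F(n)q^n,\qquad c_F(n)=\sum_x\frac{F(x)R_x(n)}{2e_x}. \]
Here $R_x(D)$ is the number of embeddings of $\frako_K$ in $\calO_x$, and Eichler's
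embedding formula says
\begin{equation}\label{eq:eichler}
c_\one(D)=h_K\qquad(D>4).
\end{equation}
For $g\in\calB$, the series $\Theta_g$ is a cusp form in Kohnen's plus space of weight
$\frac32$ and level $4N$. For $p\nmid2N$, the operator $T(p^2)$ acts on it by the
$T_p$-eigenvalue of $g$. In particular, the $\Theta_g$ are mutually orthogonal.
Moreover, $\Theta_g=0$ when $L(\frac12,g)=0$ \cite[Corollary 13.6]{Gr}. For a cusp
form $G$ of weight $k$ and level $M$, we write
\[ \|G\|_{\mathrm{Pet}}^2=\int_{\Gamma_0(M)\backslash\mathfrak H}|G(z)|^2y^k\,
\frac{dx\,dy}{y^2}. \]

\begin{lem}\label{lem:norm}
If $\langle F,\one\rangle=0$, then
$\|\Theta_F\|_{\mathrm{Pet}}^2\ll N^{5/4+\epsilon}\|F\|^2$.
\end{lem}

\begin{proof}
By orthogonality, it suffices to treat $F=g\in\calB$, and we may assume
$L(\frac12,g)\ne0$. The associated newform $f$ then has Atkin--Lehner sign $-1$. For
absolute constants $C_1,C_2>0$, we have
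\begin{align*}
L(\tfrac12,g)L(\tfrac12,g\otimes\eta_D)
&=C_1\frac{\|f\|_{\mathrm{Pet}}^2}{\sqrt D}\cdot\frac{c_g(D)^2}m,\\
L(\tfrac12,g\otimes\eta_D)
&=C_2\frac{\|f\|_{\mathrm{Pet}}^2}{\sqrt D}\cdot
\frac{c_g(D)^2}{\|\Theta_g\|_{\mathrm{Pet}}^2},
\end{align*}
where $\eta_D$ is the quadratic character of $K$. The first is Gross's formula
\cite[Proposition 13.5]{Gr} (see also \cite{BS}), in which we have used
$\sum g(x)^2/e_x=m$. The second is Kohnen's formula \cite[Corollary 1]{Ko}, which
applies provided $\Theta_g\ne0$.

By \cite{FH}, we may choose $K$, with $N$ inert, such that
$L(\frac12,g\otimes\eta_D)\ne0$. The first formula then shows $\Theta_g\ne0$, and
comparing the two gives
\[ \|\Theta_g\|_{\mathrm{Pet}}^2=\frac{C_2}{C_1}\,m\,L(\tfrac12,g). \]
Now use the convexity bound $L(\frac12,g)\ll N^{1/4+\epsilon}$.
\end{proof}

\begin{prop}\label{prop:avoid}
Let $S\subset\Cl(\calO)$ have measure $\delta>0$. The number of $K$ with $D\le X$ which
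avoid $S$ is
\[ \ll\delta^{-1}(N^{5/6}+N^{1/4}X^{1/2})(NX)^\epsilon. \]
\end{prop}

\begin{proof}
Put $F=\one_S-\delta\one$, so that $\langle F,\one\rangle=0$ and $\|F\|^2\le\delta$. Let
$Z\ge1$. For any $z\in\mathfrak H$, the number of
$\gamma\in\Gamma_\infty\backslash\Gamma_0(4N)$ with $\mathrm{Im}\,\gamma z>1/Z$ is
$O(1+Z/N)$ \cite[Lemma 2.10]{Iw}. Integrating $|\Theta_F|^2y^{3/2}$ over the region
$0\le x\le1$, $y>1/Z$ therefore gives
\[ \sum_nc_F(n)^2\int_{1/Z}^\infty e^{-4\pi ny}y^{-1/2}\,dy
\ll\Big(1+\frac ZN\Big)\|\Theta_F\|_{\mathrm{Pet}}^2. \]
For $n\le Z$, the integral is $\gg Z^{-1/2}$. By Lemma \ref{lem:norm},
\begin{equation}\label{eq:sieve}
\sum_{n\le Z}c_F(n)^2\ll\delta Z^{1/2}\Big(1+\frac ZN\Big)N^{5/4+\epsilon}.
\end{equation}

If $K$ avoids $S$ and $D>4$, then $c_F(D)=-\delta h_K$ by \eqref{eq:eichler}. Siegel's
bound gives $c_F(D)^2\gg\delta^2D^{1-\epsilon}$. So by \eqref{eq:sieve}, the number of
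such $K$ with $Z/2<D\le Z$ is
\[ \ll\delta^{-1}(N^{5/4}Z^{-1/2}+N^{1/4}Z^{1/2})(NZ)^\epsilon. \]
We sum this over dyadic $Z$ with $N^{5/6}\le Z\le2X$, and count the fields with
$D\le\max(4,N^{5/6})$ trivially.
\end{proof}

\subsection{Toric periods}
Suppose $\iota:K\to B$ is an embedding with $\iota(\frako_K)\subset\calO_x$. Then
$t\mapsto\iota(t)x$ induces a map $\Cl(K)\to\Cl(\calO)$, which sends the trivial class
to $x$. For a character $\chi$ of $\Cl(K)$, the associated period is
\[ P_{K,\chi}(\phi)=\sum_{t\in\Cl(K)}\phi(\iota(t)x)\chi^{-1}(t). \]
Let $\phi$ be a cuspidal eigenform, and $\phi_K$ its base change to $K$. Waldspurger's
theorem \cite{Wa} implies that $L(\frac12,\phi_K\otimes\chi)\ne0$ whenever
$P_{K,\chi}(\phi)\ne0$.

\begin{proof}[Proof of Theorem \ref{thm:L}]
Let $S$ be the set of classes where $\phi$ is a $\lambda$-adic unit. This is the
support of the eigenform $\phi\bmod\lambda$, so $\mu(S)\gg N^{-\epsilon}$ by Theorem
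\ref{thm:support}. By Proposition \ref{prop:avoid}, the number of $K$ which avoid $S$
satisfies the bound in the theorem.

For any other $K$, choose $x\in S$ and an embedding of $\frako_K$ in $\calO_x$. As in
\cite{MV} and \cite{MW}, summing over characters gives
\[ \sum_\chi P_{K,\chi}(\phi)=h_K\phi(x). \]
The right side has valuation $\ord_\lambda h_K$, so some term on the left has valuation
at most this. That period is nonzero, and hence so is the corresponding $L$-value.

It remains to check that there are $\gg X$ fields in the family when $N$ is large and
$X\ge N^{5/6}$. Consider the squarefree $D\le X$ with $D\equiv3\bmod4$, of which there
are $\gg X$. Only $O(X/N)$ of them are divisible by $N$. By M\"obius inversion and the
P\'olya--Vinogradov inequality, the sum of $\big(\frac{-D}N\big)$ over all of them is
\[ \ll\sum_{d\le\sqrt X}\min\big(X/d^2,\sqrt N\log N\big)
\ll X^{1/2}N^{1/4}\log N=o(X). \]
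So $N$ is inert for asymptotically half of these $D$.
\end{proof}

\begin{rem}
A bound $L(\frac12,g)\ll N^{\vartheta+\epsilon}$ in Lemma \ref{lem:norm} would replace
the exponents $\frac56$ and $\frac14$ in Theorem \ref{thm:L} by $\frac23(1+\vartheta)$
and $\vartheta$. The Lindel\"of hypothesis thus gives the range $X\ge N^{2/3+\epsilon}$.
One cannot go below this using only the size of the support of $\phi$. Indeed, by
\eqref{eq:eichler}, the rings $\frako_K$ with $D\le X$ embed in the left orders of only
$O(X^{3/2})$ ideal classes in total.
\end{rem}

\end{document}
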